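\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\bad}[2]{#1 \nrightarrow [\QQ]^{#2}_{\omega}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Fn}{Fn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\val}{val}
\title[Galvin's problem for triples]{Galvin's problem for triples and the size of the continuum}
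\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
It is shown that every model of set theory has a ccc extension, with the same value of the continuum, in which some coloring of $[\RR]^3$ into $\aleph_0$ colors takes all colors on every set of reals homeomorphic to $\QQ$.
Such a coloring exists outright on every metrizable space of size less than $\mathfrak{p}$, and Martin's Axiom gives one on $[\RR]^4$.
In the corresponding theorem of Raghavan and Todorcevic the dimension grows with the cardinality, which must be below $\aleph_\omega$.
Conversely, after adding $\beth_k^+$ Cohen reals, every finite coloring of $[\RR]^k$ takes at most $k!(k-1)!$ colors on some copy of $\QQ$.
Thus Galvin's conjecture in dimension $k \geq 3$ remains independent when the continuum is fixed at any admissible value from $\aleph_{k+1}$ on.
\end{abstract}
\maketitle

\section{Introduction}
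Let $X$ be a topological space.
A \emph{copy of $\QQ$} in $X$ is a subspace homeomorphic to the rationals.
For natural numbers $k,l,t \geq 1$, we write
\[
 X \rightarrow (\QQ)^k_{l,t}
\]
if every $c: [X]^k \to l$ takes at most $t$ values on $[Y]^k$ for some copy $Y \subseteq X$ of $\QQ$.
The least $t$ which works for all $l$, if there is one, is the \emph{$k$-dimensional Ramsey degree of $\QQ$ in $X$}.
At the other extreme, we write
\[
 \bad{X}{k}
\]
if there is $c: [X]^k \to \omega$ with $c''[Y]^k = \omega$ for every copy $Y \subseteq X$ of $\QQ$.
Reducing $c$ modulo $l$ shows that the degree does not exist in this case.

A coloring of Sierpi\'nski shows that the $k$-dimensional degree of $\QQ$ in $\RR$ cannot be smaller than $k!(k-1)!$ (see \cite{RT1}).
Let $\GG_k$ be the statement that $\RR \rightarrow (\QQ)^k_{l,k!(k-1)!}$ for all $l$.
Galvin conjectured $\GG_2$, and the higher-dimensional version of his conjecture, formulated in \cite{RT1}, asserts $\GG_k$ for every $k$.
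Raghavan and Todorcevic \cite{RT1} derived $\GG_2$ from large cardinals.
Eisworth \cite{Eis} weakened their hypothesis, and Inamdar removed it.
\begin{Theorem}[Inamdar \cite{Ina}]
If $X \subseteq \RR$ is uncountable, then $X \rightarrow (\QQ)^2_{l,2}$ for all $l$.
\end{Theorem}
In higher dimensions the known obstruction is one of cardinality.
The case $n=0$ of the following is due to Baumgartner \cite{Bau}.
\begin{Theorem}[Raghavan and Todorcevic \cite{RT2}] \label{thm:RT}
If $n \in \omega$ and $X$ is a Hausdorff space of size $\aleph_n$, then $\bad{X}{n+2}$.
\end{Theorem}
Hence $\GG_k$ implies $2^{\aleph_0} \geq \aleph_{k-1}$, and the full conjecture implies $2^{\aleph_0} \geq \aleph_{\omega+1}$.
Theorem \ref{thm:RT} says nothing about triples once the continuum exceeds $\aleph_1$, and nothing in any dimension once it exceeds $\aleph_\omega$.
It leaves open the possibility that $\GG_k$ follows from the continuum being large enough, perhaps with the help of large cardinals.

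Our main result rules this out.
We will show that $\bad{\RR}{3}$ can be forced over any model by a ccc poset which does not change the continuum (Theorem \ref{thm:main}).
Along the way we prove that $\bad{X}{3}$ for every metrizable $X$ of size less than $\mathfrak{p}$ (Theorem \ref{thm:p}).
So for metrizable spaces the dimension $n+2$ in Theorem \ref{thm:RT} drops to $3$ whenever $\aleph_n < \mathfrak{p}$.
We also prove that Martin's Axiom implies $\bad{\RR}{4}$, whatever the size of the continuum (Theorem \ref{thm:MA}).
By Inamdar's theorem, the dimension $3$ in the first two results is the least possible.

Some hypothesis is necessary in these results.
Starting from an Erd\H{o}s cardinal, Shelah \cite{Sh288} obtained a model with a very large continuum in which, in each finite dimension, finite colorings of the reals can be reduced to a bounded number of colors on an uncountable set.
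His recent paper \cite{Sh1258} does this for pairs with a small continuum and no large cardinals.
We will prove that adding $\beth_k^+$ Cohen reals to any model forces $\GG_k$ (Theorem \ref{thm:cohen}).
It follows that the bound $\aleph_{\omega+1}$ above is optimal, and that the dimension $n+2$ in Theorem \ref{thm:RT} cannot be lowered to $n-1$ in $\ZFC$.

For $k \geq 3$, then, $\GG_k$ is false when $2^{\aleph_0} \leq \aleph_{k-2}$, it may fail for any value of the continuum, and it may hold for any value from $\aleph_{k+1}$ on.
We have not been able to decide whether it may hold for the two remaining values.
\begin{Question} \label{Q:gap}
Let $k \geq 3$.
Is $\GG_k$ consistent with $2^{\aleph_0} = \aleph_{k-1}$, or with $2^{\aleph_0} = \aleph_k$?
\end{Question}

\section{Notation}
We write $\cont$ for $2^{\aleph_0}$, and $\Fn(J,2)$ for the poset of finite partial functions from $J$ to $2$.
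For distinct $x,y \in 2^\omega$, $\Delta(x,y)$ is the first place where they differ, and $\lex$ is the lexicographic order.
Let $\FFF$ be the set of continuous functions from $2^\omega$ to $\ZZ$.
Each of them depends on finitely many coordinates, so $\FFF$ is countable and its members have canonical interpretations in generic extensions.
In subscripts, $\{x,y\}$ is abbreviated to $xy$.

We use Sierpi\'nski's theorem that a space is a copy of $\QQ$ exactly when it is non-empty, countable, metrizable, and without isolated points.
In particular, non-empty open subsets and dense subsets of a copy of $\QQ$ are copies of $\QQ$.
We also use Bell's theorem \cite{Bell} that for any family of fewer than $\mathfrak{p}$ dense subsets of a $\sigma$-centered poset there is a filter meeting all of them.

\section{The main result} \label{sec:main}
The colorings in \cite{Bau} and \cite{RT2} have the feature that replacing a suitable point of a tuple by a nearby later point raises the color by one.
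We keep this idea.
In \cite{RT2} the old point is recovered from the new tuple by means of Kuratowski's set mappings \cite{Kur}, and this is what ties the dimension to the cardinality.
Our observation is that only the old color has to be recovered, and that a continuous function, chosen from a countable list, can do this.
A related use of forcing to lower the dimension of set mappings on $\omega_n$ appears in Komj\'ath and Shelah \cite{KS}.

\begin{Lemma} \label{lem:local}
Let $Y$ be a copy of $\QQ$ and let $\sigma$ map $Y$ into the ordinals.
There is a non-empty open $W \subseteq Y$ such that one of the following holds:
\begin{enumerate}
\item $W \cap \sigma^{-1}\{\alpha\}$ is a copy of $\QQ$ for some $\alpha$;
\item for every $y \in W$ and every non-empty open $U \subseteq W$ there is $z \in U$ with $\sigma(z) > \sigma(y)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Choose $W$ to minimize $\delta = \sup\{\sigma(y)+1 : y \in W\}$.
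Every non-empty open subset of $W$ gives the same supremum.
If $\delta = \alpha+1$, then $\sigma^{-1}\{\alpha\}$ is dense in $W$ and (1) holds.
If $\delta$ is a limit, then (2) holds.
\end{proof}

\begin{Lemma} \label{lem:transfer}
Let $k \geq 2$.
\begin{enumerate}
\item If $X$ has a continuous injection into $2^\omega$ whose range $Z$ satisfies $\bad{Z}{k}$, then $\bad{X}{k}$.
\item If $\bad{X}{k}$, then $\bad{X}{k+1}$.
\item If $\bad{2^\omega}{k}$, then $\bad{\RR}{k}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), the image of a copy of $\QQ$ has no isolated points, so it is a copy of $\QQ$.
Pull the coloring back.

For (2), well-order $X$ and give each $(k+1)$-set the color of its first $k$ elements.
By Lemma \ref{lem:local}, every copy of $\QQ$ contains a copy $W$ with no last element.
Every $k$-subset of $W$ is then an initial segment of a $(k+1)$-subset of $W$.

For (3), both $\QQ$ and $\RR \setminus \QQ$ embed into $2^\omega$.
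Color the $k$-subsets of each of them accordingly, and all other $k$-sets by $0$.
Lemma \ref{lem:local}, applied to the characteristic function of $\QQ$, shows that every copy of $\QQ$ in $\RR$ contains a copy lying in one of the two parts.
\end{proof}

\begin{Def}
Let $X$ be a space, let $\sigma$ map $X$ into the ordinals, and let $k \geq 2$.
A finite set $t \subseteq X$ is \emph{transversal} if $\sigma$ is 1--1 on $t$.
Its \emph{top} is the point of $t$ where $\sigma$ is largest.
A \emph{$k$-relay} on $\langle X,\sigma \rangle$ assigns a continuous $\varphi_e : X \to \ZZ$ to each transversal $e \in [X]^{k-1}$, so that for every transversal $t \in [X]^k$ with top $z$ there is $w \in t$ with
\[
 \varphi_{t \setminus \{w\}}(w) = \varphi_{t \setminus \{z\}}(z) + 1.
\]
\end{Def}

\begin{Lemma} \label{lem:relay}
Suppose that $\langle X,\sigma \rangle$ has a $k$-relay and that $\bad{\sigma^{-1}\{\alpha\}}{k}$ for every $\alpha$.
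Then $\bad{X}{k}$.
\end{Lemma}
Note that the second hypothesis is vacuous when $\sigma$ is 1--1.
\begin{proof}
Fix $\theta : \ZZ \to \omega$ such that $\theta^{-1}\{i\}$ is unbounded above for each $i$.
For a transversal $t \in [X]^k$ with top $z$, put $h(t) = \varphi_{t \setminus \{z\}}(z)$ and $c(t) = \theta(h(t))$.
On the $k$-subsets of each fiber of $\sigma$, let $c$ be the coloring given by the hypothesis.
Let $c$ be $0$ elsewhere.

Given a copy $Y$ of $\QQ$, take $W$ from Lemma \ref{lem:local}.
In case (1) we are done, so assume (2).
Then $W$ has a transversal $k$-subset.
Let $t$ be any such subset, let $z$ be its top, and let $w \in t$ be as in the definition of a relay.
The set
\[
 U = \{x \in W : \varphi_{t \setminus \{w\}}(x) = h(t)+1\}
\]
is open in $W$ and contains $w$.
Choose $z' \in U$ with $\sigma(z') > \sigma(z)$.
Then $t' = (t \setminus \{w\}) \cup \{z'\}$ is a transversal $k$-subset of $W$ with top $z'$, and $h(t') = h(t)+1$.
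So the values of $h$ on $W$ include a final segment of $\ZZ$, whence $c''[W]^k = \omega$.
\end{proof}

\begin{Lemma} \label{lem:force1}
Let $X \subseteq 2^\omega$ be well-ordered by $\prec$.
There are a $\sigma$-centered poset of size at most $|X| + \aleph_0$ and at most $|X|+\aleph_0$ dense sets such that any filter meeting them yields functions $\varphi_e \in \FFF$, for $e \in [X]^2$, with
\begin{equation} \label{eq:star}
 \varphi_{yz}(x) = \varphi_{xy}(z) + 1 \quad \text{whenever } x \prec y \prec z.
\end{equation}
\end{Lemma}
\begin{proof}
A condition is a finite partial function $p$ from $[X]^2$ to $\FFF$ such that $p_{yz}(x) = p_{xy}(z)+1$ whenever $x \prec y \prec z$ and both $\{x,y\}$ and $\{y,z\}$ are in $\dom(p)$.
The order is reverse inclusion.

Suppose $a \prec b$ and $\{a,b\} \notin \dom(p)$.
To add this pair with value $\varphi$, we need
\begin{align*}
 \varphi(x) &= p_{xa}(b)+1 && \text{when } x \prec a \text{ and } \{x,a\} \in \dom(p),\\
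 \varphi(z) &= p_{bz}(a)-1 && \text{when } b \prec z \text{ and } \{b,z\} \in \dom(p).
\end{align*}
This prescribes values at finitely many distinct points, so there is such a $\varphi \in \FFF$.
Hence for each $e \in [X]^2$ the conditions defined at $e$ are dense, and the union of a filter meeting these dense sets satisfies \eqref{eq:star}.

Given $p$, list $\bigcup \dom(p)$ as $x^p_0 \prec \dotsb \prec x^p_{m-1}$.
Choose $n$ so that the sequences $x^p_i \restriction n$ are distinct and every value of $p$ depends only on the first $n$ coordinates.
The \emph{type} of $p$ consists of $n$, the list $\langle x^p_i \restriction n : i<m \rangle$, and the partial function $\{i,j\} \mapsto p_{x^p_i x^p_j}$.
There are countably many types.
We check that a finite union of conditions of one type is a condition.

A point occurring in two of them has the same index in both, because the index is determined by its first $n$ coordinates.
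So the union is a function.
Suppose that $x \prec y \prec z$, $\{x,y\} \in \dom(p)$, and $\{y,z\} \in \dom(q)$, where $p$ and $q$ have the same type.
Write $y = x^p_j = x^q_j$ and $z = x^q_l$, so that $j<l$, and put $z' = x^p_l$.
Then $y \prec z'$, $p_{yz'} = q_{yz}$, and $z' \restriction n = z \restriction n$.
Therefore
\[
 q_{yz}(x) = p_{yz'}(x) = p_{xy}(z')+1 = p_{xy}(z)+1. \qedhere
\]
\end{proof}

\begin{Theorem} \label{thm:p}
If $X$ is a metrizable space with $|X| < \mathfrak{p}$, then $\bad{X}{k}$ for all $k \geq 3$.
\end{Theorem}
\begin{proof}
First let $X \subseteq 2^\omega$.
Well-order $X$, and let $\sigma$ be the isomorphism onto an ordinal.
By Bell's theorem and Lemma \ref{lem:force1} there are functions satisfying \eqref{eq:star}.
They form a $3$-relay on $\langle X,\sigma \rangle$, so Lemmas \ref{lem:relay} and \ref{lem:transfer} apply.

In general it suffices to find a continuous injection of $X$ into $2^\omega$.
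A metrizable space of weight at most $\cont$ embeds into the countable power of the hedgehog with $\cont$ spines \cite[4.4.9]{Eng}, and this hedgehog has a continuous injection into the plane.
So $X$ has a continuous injection into $\RR^\omega$.
As $|X| < \cont$, some translate $D$ of $\QQ$ contains no coordinate of any point of the image.
Finally, $(\RR \setminus D)^\omega$ embeds into $2^\omega$.
\end{proof}

To reach the whole of $2^\omega$ we will split it into $\aleph_1$ fibers, each handled by Lemma \ref{lem:force1}.
The triples which meet three different fibers are handled by the following structure, in which compact sets take over the role played by points in the case $n=1$ of Theorem \ref{thm:RT}.

\begin{Def}
A \emph{layering} consists of a map $\sigma : 2^\omega \to \omega_1$ and, for each $\gamma < \omega_1$, a countable partition $\AAA_\gamma$ of $X_\gamma = \{x : \sigma(x) < \gamma\}$ into non-empty sets, such that:
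\begin{enumerate}
\item $\sigma$ has a constant value $\sigma(A)$ on each $A \in \AAA_\gamma$;
\item distinct members of $\AAA_\gamma$ have disjoint closures in $2^\omega$;
\item if $\beta < \gamma$, then each $A \in \AAA_\gamma$ meets only finitely many members of $\AAA_\beta$.
\end{enumerate}
\end{Def}

\begin{Lemma} \label{lem:layer}
If $\sigma$ is the map of a layering, then $\langle 2^\omega, \sigma \rangle$ has a $3$-relay.
\end{Lemma}
\begin{proof}
Order each $\AAA_\gamma$ by $<_\gamma$ in type at most $\omega$.
By recursion on $\gamma$ we define, for each $A \in \AAA_\gamma$, a continuous function
\[
 F^\gamma_A : \overline{A} \times 2^\omega \times 2^\omega \to \ZZ.
\]
For $x \in A \in \AAA_\gamma$ and $\sigma(z) = \gamma$, we then put $\varphi_{xz}(r) = F^\gamma_A(x,z,r)$.

Suppose this has been done below $\gamma$.
Let $A,B \in \AAA_\gamma$ with $\sigma(A) \neq \sigma(B)$.
We claim that the map $(x,y,z) \mapsto \varphi_{xy}(z)$ on $A \times B \times 2^\omega$ has a continuous extension
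\[
 E_{A,B} : \overline{A} \times \overline{B} \times 2^\omega \to \ZZ.
\]
By symmetry assume $\sigma(A) < \sigma(B) = \beta$.
Then $\beta < \gamma$ and $A \subseteq X_\beta$, so by (3) the set $A$ is covered by finitely many $A_1, \dotsc, A_m \in \AAA_\beta$.
Their closures cover $\overline{A}$ and are disjoint by (2).
Hence $F^\beta_{A_1} \cup \dotsb \cup F^\beta_{A_m}$ is a continuous function, and its restriction to $\overline{A} \times \overline{B} \times 2^\omega$ is as claimed.

Now fix $A \in \AAA_\gamma$, and let
\[
 K = \bigcup \{\overline{B} : B <_\gamma A \text{ and } \sigma(B) \neq \sigma(A)\}.
\]
This is a finite union of disjoint compact sets.
If $K$ is empty, let $F^\gamma_A = 0$.
Otherwise define
\[
 F^\gamma_A(x,z,y) = E_{A,B}(x,y,z) + 1
\]
for $x \in \overline{A}$, $z \in 2^\omega$, and $y$ in one of the sets $\overline{B}$ making up $K$.
This is continuous on $\overline{A} \times 2^\omega \times K$.
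Extend it by applying a retraction of $2^\omega$ onto $K$ to the last variable.
This completes the recursion.

Let $\{x,y,z\}$ be transversal with top $z$, and let $\gamma = \sigma(z)$.
Take $A,B \in \AAA_\gamma$ with $x \in A$ and $y \in B$.
Then $\sigma(A) \neq \sigma(B)$, and after interchanging $x$ and $y$ we may assume $B <_\gamma A$.
Thus $\varphi_{xz}(y) = F^\gamma_A(x,z,y) = \varphi_{xy}(z)+1$, as required.
\end{proof}

The partitions will be added by a variant of the familiar almost disjoint coding of Martin and Solovay \cite{MS}.

\begin{Lemma} \label{lem:force2}
Let $Y \subseteq 2^\omega$, and let $f_i : Y \to \omega$ for $i<\omega$.
There is a $\sigma$-centered poset of size at most $|Y|+\aleph_0$ which adds a countable partition of $Y$ such that any two pieces are separated by a clopen subset of $2^\omega$, $f_0$ is constant on each piece, and every $f_i$ is bounded on each piece.
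\end{Lemma}
\begin{proof}
A condition consists of a number $N$, pairwise disjoint clopen sets $U_n$ and non-empty finite sets $a_n \subseteq U_n \cap Y$ for $n<N$, and a finite partial function $b$ from $N \times \omega$ to $\omega$.
We require that $f_0$ be constant on each $a_n$, and that $f_i(y) \leq b(n,i)$ whenever $y \in a_n$ and $(n,i) \in \dom(b)$.
An extension may increase $N$, shrink each $U_n$, enlarge each $a_n$, and extend $b$.

Finitely many conditions which agree on $N$, on the $U_n$, on $b$, and on the value of $f_0$ on each $a_n$ have a common extension, obtained by taking unions of the finite sets.
So the poset is $\sigma$-centered.
Any $(n,i)$ with $n<N$ can be added to $\dom(b)$.
If $y \in Y$ is in no $a_n$, choose a clopen $U \ni y$ missing all the $a_n$, subtract $U$ from each $U_n$, and put $U_N = U$ and $a_N = \{y\}$.

Let $A_n$ be the union of the sets $a_n$ occurring in the generic filter.
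By density the $A_n$ cover $Y$, and each $f_i$ is bounded on each of them.
Since the filter is directed, $f_0$ is constant on $A_n$, and $A_n \subseteq U_n$ for every condition in the filter with $n<N$.
This gives the separation.
\end{proof}

\begin{Theorem} \label{thm:main}
There is a ccc poset of size at most $\cont$ which preserves the value of $2^{\aleph_0}$ and forces that $\bad{\RR}{k}$ for all $k \geq 3$.
\end{Theorem}
\begin{proof}
We define a finite support iteration $\langle \PP_\gamma : \gamma \leq \omega_1 \rangle$.
Write $V_\gamma$ for the extension by $\PP_\gamma$.
For $x \in 2^\omega$, let $\sigma(x)$ be the least $\alpha$ with $x \in V_\alpha$.
The model $V_\gamma$ contains the set $X_\gamma = \{x : \sigma(x)<\gamma\}$, the function $\sigma \restriction X_\gamma$, and the fiber $Z_\gamma = \sigma^{-1}\{\gamma\}$.
Inductively, it also contains countable partitions $\AAA_\beta$ of $X_\beta$, each with a 1--1 enumeration, for $\beta<\gamma$.

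Over $V_\gamma$ we force with the product of two $\sigma$-centered posets.
The first is the poset of Lemma \ref{lem:force1} for some well-ordering of $Z_\gamma$.
The second is the poset of Lemma \ref{lem:force2} for $Y = X_\gamma$ and the following countably many functions.
The function $f_0$ is $\sigma$ followed by an injection of $\gamma$ into $\omega$.
For each $\beta<\gamma$ we also include the function which sends $x \in X_\beta$ to the index of the member of $\AAA_\beta$ containing $x$, and is $0$ outside $X_\beta$.
Let $\AAA_\gamma$ be the resulting partition of $X_\gamma$.

The iteration is ccc.
Since $\cont^{\aleph_0} = \cont$, induction shows that each $\PP_\gamma$ has a dense subset of size at most $\cont$ and preserves the value of the continuum.
By the chain condition, every real of $V_{\omega_1}$ lies in some $V_\gamma$ with $\gamma<\omega_1$.

Work in $V_{\omega_1}$.
The map $\sigma$ and the partitions $\AAA_\gamma$ form a layering.
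Indeed, (1) and (3) come from the choice of the functions, and (2) holds because separation by clopen sets is absolute.
So $\langle 2^\omega,\sigma \rangle$ has a $3$-relay by Lemma \ref{lem:layer}.
The functions added at stage $\gamma$ still satisfy \eqref{eq:star} on $Z_\gamma$.
Lemma \ref{lem:relay}, applied in $V_{\omega_1}$ to the well-ordered set $Z_\gamma$, gives $\bad{Z_\gamma}{3}$.
A second application of Lemma \ref{lem:relay}, now to $\langle 2^\omega,\sigma \rangle$, gives $\bad{2^\omega}{3}$.
Lemma \ref{lem:transfer} finishes the proof.
\end{proof}

At the cost of one dimension, the special iteration can be replaced by a forcing axiom.
The proof follows the pattern of Kuratowski's induction.

\begin{Theorem} \label{thm:MA}
$\MA$ implies that $\bad{\RR}{k}$ for all $k \geq 4$.
\end{Theorem}
\begin{proof}
We first show that if $Y \subseteq 2^\omega$, $|Y|<\cont$, and $d : [Y]^3 \to \ZZ$, then there is $\psi : [Y]^2 \to \FFF$ such that
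\begin{equation} \label{eq:guess}
 \text{every } t \in [Y]^3 \text{ has an element } w \text{ with } \psi_{t \setminus \{w\}}(w) = d(t).
\end{equation}
Consider the pairs $\langle s,\psi \rangle$, where $s \subseteq Y$ is finite and $\psi : [s]^2 \to \FFF$ satisfies \eqref{eq:guess} for $t \in [s]^3$, ordered by extension.
Suppose $\langle s_0,\psi^0 \rangle$ and $\langle s_1,\psi^1 \rangle$ agree on $[s_0 \cap s_1]^2$, and put $s = s_0 \cup s_1$.
For each $e \in [s]^2$ contained in neither $s_0$ nor $s_1$, choose $\psi_e \in \FFF$ with $\psi_e(w) = d(e \cup \{w\})$ for all $w \in s \setminus e$.
A triple contained in neither $s_0$ nor $s_1$ includes such an $e$, so we obtain a common extension.
As $\FFF$ is countable, the $\Delta$-system lemma now shows that the poset is ccc.
Taking $s_1$ to be a singleton shows that any point can be added to any condition.
Thus $\MA$ gives $\psi$.

Let $\langle y_\gamma : \gamma<\cont \rangle$ be a 1--1 enumeration of $2^\omega$, and put $\sigma(y_\gamma) = \gamma$.
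Suppose $\varphi_t$ has been defined for all triples $t$ from $Y = \{y_\beta : \beta<\gamma\}$.
Apply \eqref{eq:guess} to $d(t) = \varphi_t(y_\gamma)+1$, and put $\varphi_{e \cup \{y_\gamma\}} = \psi_e$ for $e \in [Y]^2$.
This recursion produces a $4$-relay on $\langle 2^\omega,\sigma \rangle$.
Now use Lemmas \ref{lem:relay} and \ref{lem:transfer}.
\end{proof}

\section{A result in the opposite direction} \label{sec:cohen}
Fix $k \geq 2$.
We will prove that adding $\beth_k^+$ Cohen reals forces $\GG_k$.
The use of names for ultrafilters together with the Erd\H{o}s--Rado theorem comes from Harrington's proof of the Halpern--L\"auchli theorem (see \cite{TF} and \cite{LZ}), and the reduction to $(k-1)!$ patterns follows Blass \cite{Bla}.
The additional difficulty is that our copy of $\QQ$ has to consist of generic reals, so we cannot pass to a homogeneous perfect set.

The first two lemmas are versions of the higher-dimensional $\Delta$-system arguments of Shelah \cite{Sh288} and Lambie-Hanson \cite{LH}.
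We prove them in the form that we need.
A finite subset $u$ of a linear order is identified with its increasing enumeration, and $u[a]$ is the set of elements of $u$ whose positions belong to $a$.

\begin{Lemma} \label{lem:canon}
Let $j \geq 1$ and $\lambda = \beth_j^+$.
For $n<\omega$, let $f_n$ be a function on $[\lambda]^{m_n}$, where $0 \leq m_n \leq j$.
There are $H \subseteq \lambda$ of order type $\omega$, sets $a_n \subseteq m_n$, and an equivalence relation $\sim$ on $\omega$ such that for all $u \in [H]^{m_n}$ and $v \in [H]^{m_{n'}}$,
\[
 f_n(u) = f_{n'}(v) \iff n \sim n' \text{ and } u[a_n] = v[a_{n'}].
\]
In particular, each $f_n$ with finite range is constant on $[H]^{m_n}$.
\end{Lemma}
\begin{proof}
Call the family \emph{indiscernible} on $H$ if the truth of $f_n(u) = f_{n'}(v)$ depends only on $n$, $n'$, and the isomorphism type of $\langle u \cup v, <, u, v \rangle$.
The conclusion implies indiscernibility, and we first check the converse.

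An indiscernible family induces an equivalence relation on the pairs $(n,u)$ with $u \in [\QQ]^{m_n}$, and this relation is invariant under $\mathrm{Aut}(\QQ,<)$.
A \emph{support} of a class is a finite set whose pointwise stabilizer fixes the class.
The class of $(n,u)$ has $u$ as a support, and the intersection of two supports is a support, as in Mostowski's ordered model \cite[Section 4.5]{Jech}.
So this class has a least support, which is $u[a_n]$ for some $a_n$ independent of $u$.
Put $n \sim n'$ if the classes of $(n,u)$ and $(n',v)$ lie in the same orbit.
Two classes in one orbit with the same least support are equal, since an order automorphism which preserves a finite set fixes it pointwise.
This gives the displayed equivalence.

We now obtain indiscernibility by induction on $j$.
Let $\mu = \beth_{j-1}$.
Take an elementary submodel $M$ of a large $H(\chi)$ which contains the family, has size $2^\mu$, is closed under $\mu$-sequences, and satisfies $M \cap \lambda = \delta \in \lambda$.
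Choose an increasing sequence $\langle \alpha_\xi : \xi<\mu^+ \rangle$ in $\delta$ as follows.
Let $S_\xi = \{\alpha_\eta : \eta<\xi\}$.
Let $A_\xi$ consist of all values $f_n(u)$ with $u \subseteq S_\xi$, together with those values $f_n(u \cup \{\delta\})$, for $u \subseteq S_\xi$, which belong to $M$.
By closure and elementarity there is $\alpha_\xi \in M$ above $S_\xi$ which satisfies exactly the same equations as $\delta$ among
\[
 f_n(u \cup \{x\}) = a, \qquad f_n(u \cup \{x\}) = f_{n'}(v \cup \{x\}) \qquad (u,v \subseteq S_\xi,\ a \in A_\xi).
\]

Let $S = \{\alpha_\xi : \xi<\mu^+\}$.
For $u \in [S]^{m_n-1}$, call $(n,u)$ \emph{free} if $f_n(u \cup \{\delta\}) \notin M$.
Suppose $\alpha_\xi$ is above $u$.
If $(n,u)$ is not free, then $f_n(u \cup \{\alpha_\xi\}) = f_n(u \cup \{\delta\})$.
If it is free, then $f_n(u \cup \{\alpha_\xi\}) \notin A_\xi$, and we call this a \emph{free value}.
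Two free values $f_n(u \cup \{\alpha\})$ and $f_{n'}(v \cup \{\beta\})$ are equal if and only if $\alpha = \beta$ and $f_n(u \cup \{\delta\}) = f_{n'}(v \cup \{\delta\})$.
So we obtain a 1--1 coding by putting
\[
 \cd(y) = \langle \alpha, f_n(u \cup \{\delta\}) \rangle
\]
when $y$ is the free value $f_n(u \cup \{\alpha\})$, and $\cd(y) = \langle \delta,y \rangle$ when $y$ is not a free value.

If $j=1$, each $f_n$ is either constant on $S$ with its value in $A_0$, or has codes $\langle \alpha, f_n(\{\delta\}) \rangle$.
So the family is indiscernible on $S$.
If $j>1$, apply the induction hypothesis on $S$ to the following functions of arity less than $j$: the identity; the indicator of ``$(n,u)$ is free''; the map $u \mapsto f_n(u \cup \{\delta\})$; both coordinates of $\cd(f_n(u \cup \{\delta\}))$; and both coordinates of $\cd(f_n(\emptyset))$ when $m_n = 0$.
On the resulting $H$, freeness depends only on $n$.
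Hence each coordinate of $\cd(f_n(v))$ is a fixed member of the new family, evaluated at $\{\max(v)\}$ or at $v \setminus \{\max(v)\}$, or is a constant of that family.
Since $\cd$ is 1--1, the original family is indiscernible on $H$.
\end{proof}

For the rest of the section $\lambda = \beth_k^+$, and $I$, $I'$ denote countable sets containing $\omega$.
For a set $L$, let $L^{(k)}$ be the set of 1--1 sequences from $L$ of length at most $k$, including the empty sequence, and let
\[
 \CC(L,I) = \Fn(L^{(k)} \times I, 2).
\]
For $x \in L$, let $r_x$ be the generic real whose $n$th digit is at the coordinate $(\langle x \rangle, n)$.
Conditions can be restricted to subsets of $L$, and moved along 1--1 maps between such sets.

A \emph{rule of arity $m$ over $I$} is a function $\Phi$ from a dense open subset of $\CC(m,I)$ to a finite set, such that $\Phi(q) = \Phi(p)$ whenever $q$ extends $p \in \dom(\Phi)$.
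If $u \in L^{(k)}$ has length $m$ and $p \in \CC(L,I)$, then $\Phi(p,u)$ denotes the value of $\Phi$ at the pullback of $p$ along $u : m \to L$.
It is defined for a dense open set of $p$.
A rule over $I$ is regarded as a rule over any $I' \supseteq I$ by ignoring the new coordinates.

\begin{Lemma} \label{lem:uniform}
Let $1 \leq m \leq k$ and $J \supseteq \lambda^{(k)} \times I$.
Let $\dot{c}$ be an $\Fn(J,2)$-name for a map from $[\lambda]^m$ to a given finite set.
There are $H \subseteq \lambda$ of order type $\omega$, a set $I' \supseteq I$, a rule $\Phi$ of arity $m$ over $I'$, and an injection $\eta : H^{(k)} \times I' \to J$ which is the identity on $H^{(k)} \times I$, such that
\[
 \eta(p) \Vdash \dot{c}(u) = \Phi(p,u)
\]
whenever $u \in [H]^m$, $p \in \CC(H,I')$, and $\Phi(p,u)$ is defined.
\end{Lemma}
\begin{proof}
For $u \in [\lambda]^m$ choose a maximal antichain deciding $\dot{c}(u)$.
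Choose distinct $f_n(u) \in J$, for $n<\omega$, which include all the coordinates it uses.
Pulling back along $n \mapsto f_n(u)$ gives a maximal antichain of $\Fn(\omega,2)$ labeled by colors.
This object is coded by countably many $2$-valued functions of $u$.
Apply Lemma \ref{lem:canon} to these functions, to the $f_n$, and to the functions
\[
 v \mapsto (v \circ \pi, i) \qquad (v \in [\lambda]^j),
\]
where $j \leq k$, $\pi$ is a permutation of $j$, and $i \in I$.
Call the last functions \emph{old}.
On the resulting $H$ the labeled antichain does not depend on $u$.
An old function is 1--1, so it depends on all of its positions, and the values of the old functions on $H$ make up $H^{(k)} \times I$.

If $f_n$ is equivalent to the old function given by $\pi$ and $i$, then $f_n(u) = (u[a_n] \circ \pi, i)$.
For each equivalence class $O$ which contains some $f_n$ but no old function, add a new element $i_O$ to $I$, and put $\eta(u[a_n], i_O) = f_n(u)$ for $f_n \in O$ and $u \in [H]^m$.
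By Lemma \ref{lem:canon} this is well defined and 1--1, and its values avoid $H^{(k)} \times I$.
Let $I'$ be the enlarged set, and let $\eta$ be the identity on $H^{(k)} \times I$.
As $J$ is uncountable, $\eta$ extends to an injection on all of $H^{(k)} \times I'$.

For each $n$ we now have $(s_n,i_n) \in m^{(k)} \times I'$ such that $f_n(u) = \eta(u \circ s_n, i_n)$ for all $u \in [H]^m$.
Move the labeled antichain to $\CC(m,I')$ along the injection $n \mapsto (s_n,i_n)$, and let $\Phi(p)$ be the label of the member which $p$ extends.
\end{proof}

Let $L$ be a linear order and $w \in L$.
Let $L^w = L \cup \{w'\}$, where $w'$ is a new point placed immediately after $w$.
For $p \in \CC(L,I)$, let $p'$ be the copy of $p$ in which $w$ is replaced by $w'$.
A \emph{splitting of $p$ at $w$} is a condition $q \in \CC(L^w,I)$ which extends $p \cup p'$ and which, for some $n$, specifies a common value for $r_w \restriction n$ and $r_{w'} \restriction n$ and sets $r_w(n) = 0$ and $r_{w'}(n) = 1$.
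Splittings always exist.

Suppose $\Phi_k, \Phi_{k-1}, \dotsc, \Phi_m$ are rules over $I$, where $\Phi_j$ has arity $j$ and, for $j<k$, the values of $\Phi_j$ are sequences of length $j$.
For finite $L$, a splitting $q$ at $w$ is \emph{good} for these rules if
\begin{equation} \label{eq:good}
 \Phi_{j+1}(q, u \cup \{w'\}) = \Phi_j(q,u)(i),
\end{equation}
with both sides defined, whenever $m \leq j<k$, $u \in [L]^j$, and $w$ is at position $i$ in $u$.
The sequence of rules is \emph{coherent} if for every finite linear order $L$ and every $w \in L$, each $p \in \CC(L,I)$ has a good splitting at $w$.

\begin{Lemma} \label{lem:coherent}
Every rule $\Phi_k$ of arity $k$ begins a coherent sequence $\Phi_k, \dotsc, \Phi_1$ over some larger countable set.
\end{Lemma}
\begin{proof}
The one-term sequence is coherent.
Suppose that $m \geq 1$ and that $\Phi_k, \dotsc, \Phi_{m+1}$ is coherent over $I$.
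For finite $L \subseteq \lambda$, $w \in L$, and $p \in \CC(L,I)$, let $S_w(L,p)$ be the set of $q \in \CC(\lambda^w,I)$ such that the restriction of $q$ to $L^w$ is a good splitting of $p$ at $w$, and $\Phi_{m+1}(q,v)$ is defined for all $v \in [L^w]^{m+1}$.
This set is non-empty by coherence, and it shrinks as $L$ and $p$ grow.

Let $G$ be generic for $\CC(\lambda,I)$.
For each $w \in \lambda$, the sets $S_w(L,p)$ with $p \in G$ have the finite intersection property.
In $V[G]$ choose an ultrafilter $\mathcal{U}_w$ containing all of them.
For $u \in [\lambda]^m$ and $i<m$, let $w$ be at position $i$ in $u$, and define
\[
 d(u)(i) = \lim_{q \to \mathcal{U}_w} \Phi_{m+1}(q, u \cup \{w'\}).
\]
The limit exists because $\Phi_{m+1}$ has finite range.
Apply Lemma \ref{lem:uniform}, with $J = \lambda^{(k)} \times I$, to a name for $d$.
This gives $H$, $I'$, $\eta$, and a rule $\Phi_m$ over $I'$.

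To see that $\Phi_k, \dotsc, \Phi_m$ is coherent over $I'$, let $L$, $w$, and $p \in \CC(L,I')$ be given.
We may assume that $L \subseteq H$ and, extending $p$, that $\Phi_m(p,u)$ is defined for all $u \in [L]^m$.
Take a generic $G$ containing $\eta(p)$.
Then $d(u) = \Phi_m(p,u)$ for $u \in [L]^m$, and the restriction $p_0$ of $p$ to $L^{(k)} \times I$ belongs to $G$.
By the definition of $d$, there is $q \in S_w(L,p_0)$ with
\[
 \Phi_{m+1}(q, u \cup \{w'\}) = \Phi_m(p,u)(i)
\]
whenever $u \in [L]^m$ has $w$ at position $i$.
Let $q_0$ be the restriction of $q$ to $L^w$.
It extends $p_0 \cup p_0'$ and uses no coordinates from $I' \setminus I$.
Hence $q_0 \cup p \cup p'$ is a condition, and it is a splitting of $p$ at $w$ satisfying \eqref{eq:good} for all $m \leq j<k$.
This condition is finite, so it lies in $V$ and has the same property there.
\end{proof}

\begin{Theorem} \label{thm:cohen}
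If $\kappa \geq \beth_k^+$, then $\Fn(\kappa,2)$ forces $\GG_k$.
\end{Theorem}
\begin{proof}
Identify the forcing with $\Fn(J,2)$, where $J \supseteq \lambda^{(k)} \times \omega$.
It adds distinct reals $r_\alpha \in 2^\omega$ for $\alpha<\lambda$.
Since $2^\omega$ embeds into $\RR$, it suffices to consider a name for a coloring $c : [2^\omega]^k \to l$.
Apply Lemma \ref{lem:uniform} to the name for $u \mapsto c(\{r_\alpha : \alpha \in u\})$, obtaining $H$, $\eta$, and a rule $\Psi$.
Define a rule of arity $k$ by
\[
 \Phi_k(p) = \langle \Psi(p,\pi) : \pi \text{ is a permutation of } k \rangle.
\]
By Lemma \ref{lem:coherent} it begins a coherent sequence $\Phi_k, \dotsc, \Phi_1$ over some $I$.
Extend $\eta$ to an injection of $H^{(k)} \times I$ into $J$.
The pullback $g$ of the generic filter along $\eta$ is generic for $\CC(H,I)$, and it gives the same reals $r_\alpha$ for $\alpha \in H$.

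Work in the extension, and order $H$ by putting $\alpha \lhd \beta$ if $r_\alpha \lex r_\beta$.
From now on finite subsets of $H$ are enumerated in the order $\lhd$.
For $u \in [H]^j$ with $1 \leq j \leq k$, let $\chi(u) = \Phi_j(p,u)$ for any $p \in g$ at which this is defined.
If $|u| = k$ and $u \circ \pi$ is increasing in the order of the ordinals, then $c(\{r_\alpha : \alpha \in u\}) = \chi(u)(\pi)$.
So each value of $\chi$ accounts for at most $k!$ colors.
It remains to find a copy of $\QQ$ on whose $k$-sets $\chi$ takes at most $(k-1)!$ values.

We claim that for every finite $s \subseteq H$, every $w \in s$, and every $n$ such that the sequences $r_x \restriction n$, for $x \in s$, are distinct, there is $z \in H \setminus s$ such that:
\begin{enumerate}
\item[(a)] $w \lhd z$ and $\Delta(r_w,r_z) \geq n$;
\item[(b)] $\chi((u \setminus \{w\}) \cup \{z\}) = \chi(u)$ whenever $w \in u \subseteq s$ and $|u| \leq k$;
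\item[(c)] $\chi(u \cup \{z\}) = \chi(u)(i)$ whenever $u \subseteq s$, $|u|<k$, and $w$ is at position $i$ in $u$.
\end{enumerate}
Take $p_0 \in g$ which specifies $r_x \restriction n$ for $x \in s$, and at which $\Phi_{|u|}(p_0,u)$ is defined for all non-empty $u \subseteq s$ of size at most $k$.
Let $p$ be any extension of $p_0$.
By coherence, applied to the linear order $\langle s,\lhd \rangle$, the restriction of $p$ to $s$ has a good splitting $q$ at $w$.
Choose $z \in H \setminus s$ not mentioned in $p$, and rename $w'$ as $z$.
Then $p \cup q$ is a condition.
It forces (a), and hence that $z$ immediately follows $w$ in $s \cup \{z\}$.
It forces (b) because $q$ extends the copy of the restriction of $p$, and (c) by \eqref{eq:good}.
The claim follows by genericity.

Starting with $s_0 = \{w_0\}$ for some $w_0 \in H$, use the claim to build $s_0 \subseteq s_1 \subseteq \dotsb$, adding one point at a time.
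Arrange that $n$ tends to infinity and that every point serves as $w$ infinitely often.
By (a), the set $Y = \{r_\alpha : \alpha \in \bigcup_t s_t\}$ has no isolated points, so it is a copy of $\QQ$.

The \emph{gaps} of $u = \{u_0 \lhd \dotsb \lhd u_{j-1}\}$ are the numbers $\Delta(r_{u_i}, r_{u_{i+1}})$ for $i<j-1$.
When they are distinct, the \emph{pattern} of $u$ is the linear order which they induce on $j-1$.
Define $\val$ on patterns as follows.
The empty pattern has value $\chi(\{w_0\})$.
If the largest gap of $\tau$ is at position $i$, and $\tau^-$ is the pattern obtained by deleting that gap, then $\val(\tau) = \val(\tau^-)(i)$.

We show by induction on $t$ that every non-empty $u \subseteq s_t$ of size at most $k$ has distinct gaps, and that $\chi(u)$ is the value of its pattern.
Let $z$ be the point added for $w$ at some step, and suppose $z \in u$.
For every earlier point $x \neq w$ we have $\Delta(r_z,r_x) = \Delta(r_w,r_x) < n$.
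If $w \notin u$, then replacing $z$ by $w$ changes neither the gaps nor, by (b), the value of $\chi$.
If $w \in u$, then $w$ and $z$ are consecutive in $u$, their gap is strictly the largest, and the other gaps are those of $u \setminus \{z\}$.
In this case (c) gives the conclusion.

There are $(k-1)!$ patterns of $k$-sets, so $c$ takes at most $k!(k-1)!$ values on $[Y]^k$.
\end{proof}

The cardinal in Lemma \ref{lem:canon} cannot be lowered under $\GCH$.
By Kuratowski's theorem there is a mapping from $[\omega_k]^k$ to countable subsets of $\omega_k$ with no free set of size $k+1$, and an enumeration of its values, together with the identity, violates the conclusion of that lemma on $\omega_k$.
So a positive answer to Question \ref{Q:gap} would need a different argument.
We finish by combining the results of the two sections.

\begin{Cor} \label{cor:indep}
Assume $\GCH$, let $k \geq 3$, and let $\kappa$ be a cardinal of uncountable cofinality.
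\begin{enumerate}
\item There is a ccc extension in which $2^{\aleph_0} = \kappa$ and the Ramsey degree of $\QQ$ in $\RR$ does not exist in any dimension greater than $2$.
\item If $\kappa \geq \aleph_{k+1}$, there is a ccc extension in which $2^{\aleph_0} = \kappa$ and the $k$-dimensional Ramsey degree of $\QQ$ in $\RR$ is exactly $k!(k-1)!$.
\end{enumerate}
\end{Cor}
\begin{proof}
Adding $\kappa$ Cohen reals makes $2^{\aleph_0} = \kappa$.
For (1), follow this by the poset of Theorem \ref{thm:main}.
For (2), use Theorem \ref{thm:cohen} and Sierpi\'nski's lower bound.
\end{proof}

\begin{Cor}
If $\ZFC$ is consistent, then it is consistent that $2^{\aleph_0} = \aleph_{\omega+1}$ and $\GG_k$ holds for every $k$.
By Theorem \ref{thm:RT}, no smaller value of the continuum is possible.
\end{Cor}
\begin{proof}
Add $\aleph_{\omega+1}$ Cohen reals to a model of $\GCH$ and apply Theorem \ref{thm:cohen} for each $k$.
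\end{proof}

Finally, the poset of Theorem \ref{thm:main} has size at most $\cont$, so it preserves measurable, Woodin, and supercompact cardinals.
Hence no consistent combination of such cardinals with a prescribed value $2^{\aleph_0} = \aleph_\alpha$ implies $\GG_3$.

\end{document}
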